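\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathrm i}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fp}{\mathfrak p}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\cdet}{cdet}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\title{On the spectrum of the Gaudin model at a pole of arbitrary order via Stokes matrices}
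\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the joint spectrum of the $\gl_n$ Gaudin Hamiltonians with a pole of arbitrary order at infinity, acting on unitary modules over the truncated current algebra. For every real irregular type with regular leading term, the spectrum is pure point and simple. It consists exactly of the differential operators with entire solutions and prescribed local data whose Stokes matrices in complex conjugate directions are mutually inverse. This gives an analytic Langlands correspondence with wild ramification for the compact form of ${\rm GL}_n$ on the projective line, and a Shapiro type reality theorem for entire functions of higher order. At a third order pole, we show that the eigenbasis factorizes at large isomonodromic time.
\end{abstract}

\section{Introduction}

This paper concerns the $n\times n$ matrix
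\begin{equation}\label{Lax}
L(z)=L^\infty(z)+\sum_{a=1}^l\frac{E^{(a)}}{z-z_a},\qquad
L^\infty(z)=Uz^m+A_{m-1}z^{m-1}+\cdots+A_0,
\end{equation}
whose entries are operators in a Hilbert space. Here $n\ge2$, $m\ge1$, the points $z_a$ are real and distinct, and $U=\diag(u_1,\ldots,u_n)$ with $u_1<\cdots<u_n$. The form $L(z)dz$ has a pole of order $m+2$ at infinity. The entries satisfy $L_{ij}(z)^*=L_{ji}(\bar z)$ and
\begin{equation}\label{comm}
(w-z)[L_{ij}(z),L_{kp}(w)]
=\delta_{jk}\bigl(L_{ip}(z)-L_{ip}(w)\bigr)-\delta_{pi}\bigl(L_{kj}(z)-L_{kj}(w)\bigr).
\end{equation}

For $m=l=1$, the matrix $\I L(z)$ quantizes the coefficient of the skew-Hermitian system whose Stokes matrices are factorized by Xu in \cite{Xu}. The motivation given there is the WKB approximation of irregular Knizhnik--Zamolodchikov (KZ) equations \cite{FR,Xu2}, which is expected to produce crystal like operators in a distinguished basis. The natural candidate is the eigenbasis of the Gaudin Hamiltonians of $L(z)$. One therefore wants to know whether these Hamiltonians single out a basis, and what labels it.

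For poles of order at most two the modules are finite dimensional and the answer is known. The spectrum is simple and consists of the opers without monodromy, by Mukhin, Tarasov and Varchenko \cite{MTV2,MTV3,MTV4} and by Feigin, Frenkel and Rybnikov \cite{FFR}. For higher order poles, Feigin, Frenkel and Toledano Laredo \cite{FFTL} constructed the Hamiltonians and showed that their eigenvalues are irregular opers. This leaves the question of which opers occur. Etingof, Frenkel and Kazhdan \cite{EFK} interpret the tame Gaudin model as the analytic Langlands correspondence for a compact real form, see also \cite{GW}. In the wild case one expects a condition on Stokes data, as Klyuev and Wang point out for ${\rm PGL}_2(\C)$ in \cite{KW}. In Theorem \ref{thm1} we find this condition for \eqref{Lax}, and prove completeness and multiplicity one for all $n$ and $m$. Beyond order two, the only earlier descriptions of the unitary spectrum that we know are for $n=2$: the harmonic oscillator, and the quartic oscillator of Buslaev and Grecchi \cite{BG}.

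\subsection{Unitary modules and Gaudin Hamiltonians}

Let $J$ be the simply connected nilpotent Lie group with Lie algebra
\[
\fj=\tau^{-1}\mathfrak u(n)[\tau^{-1}]\big/\tau^{-m-2}\mathfrak u(n)[\tau^{-1}].
\]
We give $X\tau^{-s}$ degree $s$, and expand $E_{ij}/(z-\tau)$ at $\tau=\infty$ to define
\[
L^\infty_{ij}(z)=-\sum_{s=0}^m z^sE_{ij}\tau^{-s-1}\in\fj_\C[z].
\]
A \emph{real irregular type} is a tuple $q=(q_1,\ldots,q_n)$ of real polynomials $q_i=u_iz^m+\cdots$ with $u_1<\cdots<u_n$. These tuples form a convex set $\cQ$. Put
\[
Q_i(z)=\int_0^zq_i,\qquad Q=\diag(Q_1,\ldots,Q_n),\qquad N=\frac{mn(n-1)}2 .
\]
Let $(\rho_q,H_q)$ be the irreducible unitary representation of $J$ that Kirillov's theory attaches to the linear form $\chi_q:L^\infty_{ij}(z)\mapsto\delta_{ij}q_i(z)$. We have $H_q\cong L^2(\R^N)$, and the smooth vectors form the Schwartz space $\cS$, see Section \ref{model}.

Fix partitions $\lambda^{(1)},\ldots,\lambda^{(l)}$ with at most $n$ parts, where $l=0$ is allowed. Let $V=\bigotimes_aV_{\lambda^{(a)}}$ be the product of the corresponding irreducible $U(n)$-modules, and let $E^{(a)}_{ij}$ be the action of $E_{ij}$ on the $a$-th factor. Then \eqref{Lax} acts on $\cS\otimes V$. The \emph{Gaudin Hamiltonians} $\widehat B_k(z)$ are the coefficients of Talalaev's operator
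\[
\widehat\cD=\cdet(\partial_z-L(z))=\partial_z^n+\sum_{k=1}^n\widehat B_k(z)\partial_z^{n-k},
\]
where $\cdet M=\sum_\sigma{\rm sgn}(\sigma)M_{\sigma(1)1}\cdots M_{\sigma(n)n}$. They commute, and they are symmetric for real $z$. Replacing them by their values $B_k(z)$ on a joint eigenvector $v$ gives a scalar operator $\cD_v$, which we call the \emph{eigenvalue} of $v$.

\subsection{Stokes matrices and the spectrum}

An operator $\cD=\partial_z^n+\sum_kB_k(z)\partial_z^{n-k}$ with rational coefficients has \emph{type $q$} if
\begin{equation}\label{type}
B_k(z)=(-1)^ke_k(q_1(z),\ldots,q_n(z))+O(z^{(k-1)m-1}),\qquad z\to\infty,
\end{equation}
where $e_k$ is the elementary symmetric polynomial. Put $\theta_k=k\pi/(m+1)$ and $\delta=\pi/(4m+4)$. By the standard theory \cite{BJL}, there is $\mu\in\C^n$, called the \emph{exponent}, such that for each $k\in\Z$ there is a unique row of solutions $Y_k=(Y_{k,1},\ldots,Y_{k,n})$ with
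\begin{equation}\label{can}
Y_{k,i}(z)=e^{Q_i(z)}z^{\mu_i}\bigl(1+O(z^{-1})\bigr),\qquad \theta_k-\delta\le\arg z\le\theta_{k+1}+\delta .
\end{equation}
The Stokes matrices are defined by $Y_k=Y_{k-1}S_k$. They are upper unitriangular for even $k$ and lower unitriangular for odd $k$.

\begin{defi}
An operator of type $q$ is \emph{folded} if all its solutions are entire and
\begin{equation}\label{fold}
S_0=1,\qquad S_{-k}=S_k^{-1}\quad(1\le k\le m).
\end{equation}
\end{defi}

Condition \eqref{fold} says that $Y_{-1-k}=Y_k$ for $0\le k\le m$: the same solutions are canonical in a sector and in its mirror image. Let $\Op(q,\mathbf z,\boldsymbol\lambda)$ be the set of folded operators of type $q$ that are regular on $\C\setminus\{z_1,\ldots,z_l\}$, and whose solutions have at $z_a$ the vanishing orders
\begin{equation}\label{orders}
\lambda^{(a)}_n,\quad\lambda^{(a)}_{n-1}+1,\quad\ldots,\quad\lambda^{(a)}_1+n-1 .
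\end{equation}
No reality condition is imposed on their coefficients.

\begin{thm}\label{thm1}
Let $q\in\cQ$ and let $z_1,\ldots,z_l$ be distinct real points. Then $H_q\otimes V$ has an orthonormal basis of joint eigenvectors of the Gaudin Hamiltonians, lying in $\cS\otimes V$. Every joint eigenspace is a line, and $v\mapsto\cD_v$ is a bijection from the set of these lines onto $\Op(q,\mathbf z,\boldsymbol\lambda)$.
\end{thm}

In particular, $\widehat B_k(z)$ is essentially self-adjoint for real $z$. The proof has three steps. First, the Gaudin algebra contains a Laplacian of $J$, which makes the spectrum discrete. Second, the Cauchy kernel of $\widehat\cD$ at $(x,\bar x)$ is an average of unitary operators, up to polynomial factors. Its growth then forces \eqref{fold}. Third, once enough apparent singularities are added, the folded operators form a connected manifold. The spectrum fills this manifold with a constant multiplicity, which we compute in a harmonic limit.

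The idea that a Hecke operator solves the oper equation is taken from \cite{EFK}, and related generating series appear in \cite{ALTZ}. The comparison of Weyl modules with a Wronski map in the third step follows \cite{MTV3}.

\subsection{Factorization at a third order pole as $t\to+\infty$}

Let $m=l=1$, $z_1=0$ and $q_i=u_iz+td_i$ with $d_1<\cdots<d_n$. Then $H_q$ is a Fock space, and
\[
L^\infty_{ii}=q_i,\qquad L^\infty_{ij}=\sqrt{u_j-u_i}\,a_{ij},\qquad L^\infty_{ji}=\sqrt{u_j-u_i}\,a_{ij}^*\qquad(i<j),
\]
where the $a_{ij}$ are independent annihilation operators. Let $|\nu\rangle$, $\nu\in\Z_{\ge0}^N$, be the occupation number basis, and put $D=\diag(d_1,\ldots,d_n)$. The coefficients of $\cdet(\partial_\zeta-D-E/\zeta)$, which has a second order pole, are diagonalizable on $V_\lambda$ with simple spectrum \cite{MTV4,FFR}. Let $\{v_b\}$ be their eigenbasis. The following is a quantum counterpart of the degeneration in \cite{Xu}.

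\begin{thm}\label{thm2}
Assume that the slopes $(d_i-d_j)/(u_i-u_j)$, $i<j$, are distinct. The joint eigenlines in $H_q\otimes V_\lambda$ form continuous families for $t\in\R$. As $t\to+\infty$, these families converge to the lines $\C\,|\nu\rangle\otimes v_b$, and each such line is the limit of exactly one family. Thus $\Op(q,0,\lambda)$ is labelled by the pairs $(\nu,b)$.
\end{thm}

\subsection{Applications: real Wronskians, anharmonic oscillators and KZ equations}

\paragraph{Real Wronskians.} The Wronskian of a folded operator is a multiple of $W(z)e^{Q_1+\cdots+Q_n}$ for a monic polynomial $W$, its \emph{Wronski polynomial}. Since symmetric operators have real eigenvalues, Theorem \ref{thm1} gives the following.

\begin{cor}
If the Wronski polynomial of a folded operator of type $q\in\cQ$ has only real zeros, then the operator has real coefficients, and its kernel has a basis of real entire functions.
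\end{cor}

This extends the Shapiro--Shapiro theorem of \cite{MTV2,MTV4} from polynomials and quasi-exponentials to entire functions of order $m+1$, with arbitrary $S_1,\ldots,S_m$. For trivial Stokes matrices it says that monic polynomials $p_i$ are real whenever the Wronskian of $p_1e^{Q_1},\ldots,p_ne^{Q_n}$ has only real zeros.

\paragraph{Anharmonic oscillators.} Take $n=m=2$, $l=0$ and $q_2=-q_1=z^2+c$. Then $H_q\cong L^2(\C)$ and
\[
\widehat\cD=\partial_z^2-(z^4+2cz^2+2\hat\jmath z+\hat h),\qquad \hat h=-\nabla^2+(|w|^2/2-c)^2,
\]
where $\hat\jmath$ is the angular momentum. So $(j,h)$ is a joint eigenvalue exactly when $y''=(z^4+2cz^2+2jz+h)y$ has a nonzero solution decaying on both rays $\arg z=\pm\pi/3$, and another decaying on both rays $\arg z=\pm2\pi/3$. This is a form of the isospectrality in \cite{BG}. Theorem \ref{thm1} extends it to all ranks and degrees.

\paragraph{Irregular KZ equations.} Theorem \ref{thm1} gives a basis of the unitary module, canonical up to phases, at every real irregular type. In Theorem \ref{thm2}, the $v_b$ tend to the Gelfand--Tsetlin basis as $d_1\ll\cdots\ll d_n$ \cite{Ryb}. This provides a basis of the kind anticipated in \cite{Xu}. We do not compute the WKB limit of the KZ Stokes matrices in this basis, and we do not treat several irregular poles.

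\section{Discreteness of the spectrum}

We will use \eqref{Lax} with $V$ replaced by a finite dimensional $\gl_n[\tau]$-module $F$, not necessarily unitary. Thus $L=L^\infty+L^F$, where $L^F_{ij}(z)$ is the action of $E_{ij}/(z-\tau)$.

On tensor products of evaluation modules, the $\widehat B_k(z)$ commute and are fixed by the anti-involution $L_{ij}\mapsto L_{ji}$ \cite{Tal,MTV1}. The same then holds for any solution of \eqref{comm}. Indeed, its Taylor coefficients at a regular point represent $\tau^{-1}\gl_n[\tau^{-1}]$, and tensor products of evaluation modules separate the elements of the enveloping algebra. A direct computation with \eqref{comm} gives
\begin{equation}\label{trL2}
\widehat B_1=-\tr L,\qquad \tr L^2=\widehat B_1^2-2\widehat B_2+(n-1)\widehat B_1' .
\end{equation}

\subsection{A model for the representation}\label{model}

Let $\mathfrak m\subset\fj$ be the $2N$-dimensional space of off-diagonal elements of degree at most $m$. The form $\chi_q([X,X'])$ vanishes when the degrees add up to more than $m+1$. As $U$ is regular, it pairs the parts of $\mathfrak m$ of degrees $s$ and $m+1-s$ perfectly. So it is nondegenerate on $\mathfrak m$, and its kernel is spanned by the diagonal elements and the elements of degree $m+1$.

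Let $\fp$ be spanned by the diagonal elements, the elements of degree greater than $(m+1)/2$, and, for odd $m$, by $\mathfrak{so}(n)\tau^{-(m+1)/2}$. It is a subalgebra of codimension $N$ with $\chi_q([\fp,\fp])=0$, hence a polarization for every $q$. So $H_q$ consists of functions on $J$ with $\phi(e^Xg)=e^{\chi_q(X)}\phi(g)$ for $X\in\fp$, and $J$ acts by right translation.

Choose homogeneous $X_1,\ldots,X_N\in\mathfrak m$, of degrees $s_1\ge\cdots\ge s_N$, spanning a complement to $\fp$. Put $\gamma(\xi)=e^{\xi_1X_1}\cdots e^{\xi_NX_N}$. The map $\phi\mapsto\phi\circ\gamma$ identifies $H_q$ with $L^2(\R^N)$ and the smooth vectors with $\cS$ \cite[Section 4.1]{CG}. Write
\[
\Ad(\gamma(\xi))X=\eta_X(\xi)+\sum_ac_{X,a}(\xi)(\partial_a\gamma)\gamma^{-1},\qquad\eta_X(\xi)\in\fp .
\]
Then $\eta_X,c_{X,a}$ are polynomials and $\rho_q(X)=\sum_ac_{X,a}\partial_a+\chi_q(\eta_X)$. For $0\le\varepsilon\le1$ define
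\[
A_X(q,\varepsilon)=\sum_ac_{X,a}(\varepsilon\xi)\partial_a+\varepsilon^{-1}\bigl(\chi_q(\eta_X(\varepsilon\xi))-\chi_q(X)\bigr).
\]
This is polynomial in $\varepsilon$. For $\varepsilon>0$, a dilation of $\R^N$ conjugates it to $\varepsilon\rho_{q/\varepsilon^2}(X)-\varepsilon^{-1}\chi_q(X)$. Hence
\begin{equation}\label{contr}
[A_X,A_{X'}]=\varepsilon A_{[X,X']}+\chi_q([X,X']).
\end{equation}

\begin{lem}\label{gen}
At $\varepsilon=0$, the map $X\mapsto A_X$ is an isomorphism from $\mathfrak m_\C$ onto the span of the $\xi_a,\partial_a$, and it kills the kernel of $\chi_q([\cdot,\cdot])$. For all $(q,\varepsilon)$, each $\xi_a$ and $\partial_a$ is a noncommutative polynomial in the $A_X$, with coefficients continuous in $(q,\varepsilon)$.
\end{lem}
\begin{proof}
The operators $A_X(q,0)$ are linear in $\xi,\partial$, so the first claim follows from \eqref{contr}. Give $\xi_a$ weight $s_a$, give $\partial_a$ weight $m+1-s_a$, and give the coefficients of $z^{m-s}$ in $q$ weight $s$. If $X\in\mathfrak m$ has degree $m+1-s$, then $A_X$ is homogeneous of weight $s$ and has no constant term. So it equals $A_X(Uz^m,0)$ plus terms involving only variables $\xi_a,\partial_a$ of weight less than $s$. The forms $A_X(Uz^m,0)$ span the variables of weight $s$. The second claim follows by induction on $s$.
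\end{proof}

\subsection{The Laplacian and its perturbations}

Choose distinct real points $w_1,\ldots,w_m$ which are not poles of $L$, and set
\[
\Delta_F=\sum_{a=1}^m\tr L(w_a)^2 .
\]
By \eqref{trL2}, this is a polynomial in the Hamiltonians. For $F=\C$ we write $\Delta$ or $\Delta_q$. The real and imaginary parts of the $L^\infty_{ij}(w_a)$, multiplied by $\I$, form a basis of $\fj$ modulo the elements of degree $m+1$, which act by scalars. So $\Delta$ is, up to a constant, the Laplacian of a basis of $\fj$. By Nelson's theorems \cite{Nel}, it is essentially self-adjoint on $\cS$, and $\cS=\bigcap_d\cH^d$, where $\cH^d$ is the domain of $(1+\Delta)^{d/2}$.

We consider two families $\Delta(\sigma)$.
\begin{itemize}
\item[(I)] The operators $\Delta_q$, with $\sigma=q$ in a compact subset of $\cQ$.
\item[(II)] Take $q_i^0=u_i\prod_a(z-w_a)$, and replace each $L^\infty_{ij}(w_a)$ in $\Delta$ by the corresponding $A_X(q^0,\varepsilon)$, with $\sigma=\varepsilon\in[0,1]$.
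\end{itemize}
In (II), $\chi_{q^0}$ vanishes on $L^\infty_{ij}(w_a)$. So $\Delta(\varepsilon)$ is unitarily equivalent to $\varepsilon^2\Delta_{q^0/\varepsilon^2}$ for $\varepsilon>0$. By Lemma \ref{gen}, $\Delta(0)$ is a positive definite harmonic oscillator, whose lowest eigenvalue is simple.

\begin{lem}\label{cont}
In both families, $\Delta(\sigma)$ has compact resolvent. Let $R$ not be an eigenvalue of $\Delta(\sigma_0)$, and let $\Pi_\sigma$ be the spectral projection of $\Delta(\sigma)$ on $[0,R]$. Near $\sigma_0$, the rank of $\Pi_\sigma$ is constant and $\Pi_\sigma\phi$ is a continuous $\cS$-valued function of $\sigma$ for every $\phi$. In particular, for some $q\in\cQ$ the Hamiltonians have a simple eigenvalue on $H_q$.
\end{lem}
\begin{proof}
Write $\Delta(\sigma)=\sum_\alpha T_\alpha^2$ with $T_\alpha$ symmetric. The $T_\alpha$ and $1$ span the same space as the $A_X$ and $1$, and by \eqref{contr} the structure constants of this Lie algebra are bounded in $\sigma$. Put $\|v\|_d^2=\sum_{|I|\le d}\|T_Iv\|^2$, where $T_I$ runs over the words in the $T_\alpha$. The difference $\sum_{|I|=d}T_I^*T_I-\Delta^d$ is a combination of words of length at most $2d-1$. Its expectation is therefore at most $C\|v\|_d\|v\|_{d-1}$ in modulus. Induction on $d$ gives, uniformly in $\sigma$,
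\begin{equation}\label{nelson}
C_d^{-1}\|v\|_d^2\le\langle(1+\Delta(\sigma))^dv,v\rangle\le C_d\|v\|_d^2,\qquad v\in\cS .
\end{equation}
By \eqref{nelson} and Lemma \ref{gen}, the unit vectors in the ranges of all the $\Pi_\sigma$ lie in one bounded, hence relatively compact, subset of $\cS$. So these ranges are finite dimensional and the resolvent is compact.

The operators $\Delta(\sigma)$ have the common core $\cS$, on which they depend continuously on $\sigma$. Hence $\Pi_\sigma\to\Pi_{\sigma_0}$ strongly \cite[Theorems VIII.24--25]{RS}. Strong convergence is uniform on compact sets, so $(1-\Pi_{\sigma_0})\Pi_\sigma$ and $(1-\Pi_\sigma)\Pi_{\sigma_0}$ tend to zero in norm. Thus the ranks agree near $\sigma_0$, and compactness gives convergence in $\cS$. The same argument applies at nearby parameters.

In family (II), the lowest eigenvalue is therefore simple for small $\varepsilon>0$. Its eigenline is preserved by all the Hamiltonians, which proves the last claim.
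\end{proof}

Now fix $q$. We have $\Delta_F=\Delta\otimes1+\Gamma$ with $\Gamma\in(\C+\rho_q(\fj_\C))\otimes\End F$.

\begin{lem}\label{pert}
Let $\Gamma=\Gamma_\sigma$ be a holomorphic family of operators of this form. Then $\Delta\otimes1+\Gamma_\sigma$ has compact resolvent. Its Riesz projections take values in $\cS\otimes F$, and are holomorphic in $\sigma$ as maps into each $\cH^d\otimes F$.
\end{lem}
\begin{proof}
By \eqref{nelson}, $\Gamma_\sigma$ maps $\cH^{d+1}\otimes F$ boundedly to $\cH^d\otimes F$. It thus has relative bound zero with respect to $\Delta$, and we have a holomorphic family of type (A) with compact resolvent $R_\sigma(\zeta)$ \cite[Chapter VII]{Kato}. The identity
\[
R_\sigma(\zeta)=(1+\Delta)^{-1}\bigl(1+(\zeta+1-\Gamma_\sigma)R_\sigma(\zeta)\bigr)
\]
shows inductively that $R_\sigma(\zeta):\cH^d\otimes F\to\cH^{d+2}\otimes F$ is holomorphic. The same holds for a Riesz projection, and a projection equals its own powers.
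\end{proof}

The ranges of the Riesz projections of $\Delta_F$ are thus finite dimensional and invariant under the Hamiltonians. Let $G(F,\cD)\subset\cS\otimes F$ be the joint generalized eigenspace with eigenvalue $\cD$. It lies in one of these ranges, and it is an exact functor of $F$.

For $F=V$ with real $z_a$, the operator $\Delta_V$ is self-adjoint. Diagonalizing the Hamiltonians on its eigenspaces gives the orthonormal eigenbasis in Theorem \ref{thm1}. In this case the Hamiltonians act on $G(V,\cD)$ by scalars.

\subsection{Local data of the eigenvalues}

\begin{lem}\label{formal}
Every eigenvalue on $\cS\otimes F$ has type $q$. Its exponent is the joint eigenvalue of operators $\hat\mu_i=\hat\mu_i^\infty\otimes1+1\otimes E_{ii}$, which commute with the Hamiltonians. Here $\hat\mu_i^\infty\in\rho_q(U(\fj_\C))$ does not depend on $F$.
\end{lem}
\begin{proof}
In a monomial of $\widehat B_k$, each derivative and each factor $L^F$ lowers the order at infinity by $m+1$. So for $s\le m$, the coefficient $c\in U(\fj_\C)$ of $z^{km-s}$ comes only from the principal $k\times k$ minors of $L^\infty$. Give the coefficient of $z^{m-s'}$ in $L^\infty$ weight $s'$. Two coefficients commute if their weights add up to at most $m$. Hence $c$, which has weight $s$, can be computed commutatively.

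For $g\in J$, the map $\Ad(g)$ does not increase weights. It sends $L^\infty$ to the polynomial part of $g(z)^TL^\infty(z)(g(z)^T)^{-1}$. Taking the polynomial part changes the minors by $O(z^{(k-1)m-1})$, so $c$ is $\Ad(J)$-invariant.

A monomial of $c$ with an off-diagonal factor has at least two such factors. One of them has weight at most $m/2$, so it lies in $\fp_\C\cap\ker\chi_q$. Therefore $(\rho_q(c)\phi)(1)=c(q)\phi(1)$, where $c(q)$ is the value of $c$ at $L^\infty=\diag(q_i)$. By invariance, $\rho_q(c)=c(q)$. This proves \eqref{type}.

Let $\beta_k$ be the coefficient of $z^{(k-1)m-1}$ in $B_k$. Substituting \eqref{can} in the equation gives
\[
\mu_i\prod_{j\ne i}(u_i-u_j)=-\sum_k\beta_ku_i^{n-k}+{\rm const}(q).
\]
We define $\hat\mu_i$ by the same formula. Since $L^F_{ij}=E_{ij}/z+O(z^{-2})$, the module $F$ contributes $-E_{ii}\prod_{j\ne i}(u_i-u_j)$ to $\sum_k\hat\beta_ku_i^{n-k}$.
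\end{proof}

To let the points $z_a$ move and collide, we use the $\gl_n[\tau]$-module
\[
\bigl((\C^n)^{\otimes M}\otimes\C[x_1,\ldots,x_M]\bigr)^{\mathfrak S_M},
\]
where $\tau$ acts as $x_a$ on the $a$-th factor. It is free of rank $n^M$ over the symmetric polynomials. Let $F_W$ be its fiber at the monic polynomial $W=\prod_a(z-x_a)$. The operator $W(z)L^{F_W}(z)$ is polynomial in $z$ and in the coefficients of $W$. If the roots are distinct, $F_W$ is the product $\bigotimes_a\C^n(x_a)$ of evaluation modules. By continuity of traces, these two modules have the same composition factors for every $W$.

\begin{lem}\label{weyl}
Let $W=\prod_a(z-z_a)^{|\lambda^{(a)}|}$.
\begin{itemize}
\item[(a)] Every eigenvalue on $\cS\otimes V$ is an eigenvalue on $\cS\otimes F_W$, and its indicial roots at $z_a$ are \eqref{orders}.
\item[(b)] If $\cD$ has these indicial roots and $G(F_W,\cD)\ne0$, then $G(V,\cD)$ is a nonzero quotient of $G(F_W,\cD)$. The two are isomorphic if each $\lambda^{(a)}$ is $(1)$ or $(1^n)$.
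\end{itemize}
\end{lem}
\begin{proof}
The coefficient of $(z-z_a)^{-k}$ in $\widehat B_k$ is the same as for $\cdet(\partial_z-E^{(a)}/(z-z_a))$. It is central in $U(\gl_n)$, by Capelli's theorem. On a highest weight vector, this operator becomes the ordered product $\prod_i(\partial_z-\lambda_i^{(a)}/(z-z_a))$, with indicial roots \eqref{orders}.

By Schur--Weyl duality, the composition factors of $F_W$ are the modules $\bigotimes_aV_{\nu^{(a)}}(z_a)$ with $|\nu^{(a)}|=|\lambda^{(a)}|$. They are distinguished by their indicial roots. The factor $V$ occurs, and it occurs once in the last case of (b). Both claims now follow from the exactness of $G(\cdot,\cD)$.
\end{proof}

\section{Hecke operators and Stokes matrices}

The \emph{Cauchy kernel} $K(x,y)$ of a monic operator $\cD$ of order $n$ is the solution in $x$ satisfying
\[
K(x,y)=\frac{(x-y)^{n-1}}{(n-1)!}+O((x-y)^n).
\]
Let $P$ run over the rank one orthogonal projections of $\C^n$, with invariant probability measure $dP$. Put $L_P(z)=\sum_{i,j}P_{ij}L_{ij}(z)$. By \eqref{comm}, the operators $L_P(z)$ commute for fixed $P$.

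\subsection{A formula for the Cauchy kernel}

\begin{pro}\label{cauchy}
Let $x_0$ be a regular point of $L$, and let $v\in\cS\otimes F$ be an eigenvector whose eigenvalue has Cauchy kernel $K$. As formal power series in $x-x_0$ and $y-x_0$,
\begin{equation}\label{hecke}
K(x,y)\,v=\frac{(x-y)^{n-1}}{(n-1)!}\int\exp\Bigl(\int_y^xL_P(z)\,dz\Bigr)v\;dP .
\end{equation}
\end{pro}
\begin{proof}
By \eqref{comm}, the matrix $\mathsf M=\partial_z-L(z)$ satisfies $[\mathsf M_{ij},\mathsf M_{kp}]=[\mathsf M_{kj},\mathsf M_{ip}]$. For such a matrix, the MacMahon master theorem (\cite{GLZ}, \cite[Section 3.2]{Mol}) states that
\[
\cdet(1-s\mathsf M)^{-1}=\sum_{k\ge0}s^k\tr({\rm Sym}_k\,\mathsf M_1\cdots\mathsf M_k).
\]
Here ${\rm Sym}_k$ is the symmetrizer on $(\C^n)^{\otimes k}$, and $\mathsf M_a$ acts in the $a$-th factor. By Schur's lemma, ${\rm Sym}_k=\binom{n+k-1}k\int P^{\otimes k}dP$. Moreover $\tr(P^{\otimes k}\mathsf M_1\cdots\mathsf M_k)=(\partial_z-L_{P^T})^k$, and transposition preserves $dP$. Hence
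\[
\cdet(1-s\mathsf M)^{-1}=\int\bigl(1-s(\partial_z-L_P)\bigr)^{-n}dP .
\]
The substitution $\partial_z\mapsto\partial_z-s^{-1}$ embeds the ring of formal pseudodifferential operators in the ring of Laurent series in $s$ with differential operator coefficients. So the last identity is equivalent to
\begin{equation}\label{inverse}
\widehat\cD^{-1}=\int(\partial_z-L_P)^{-n}dP .
\end{equation}

To $A=\sum_ka_k\partial_z^{-k}$ attach the kernel $\sum_{k\ge1}a_k(x)(x-y)^{k-1}/(k-1)!$. Left multiplication of $A$ by a differential operator corresponds to applying that operator in $x$. Hence the kernel of the inverse of a monic operator is its Cauchy kernel. The Cauchy kernel of $(\partial_z-L_P)^n$ is $\frac{(x-y)^{n-1}}{(n-1)!}\exp\int_y^xL_P$. By \eqref{inverse}, the right hand side of \eqref{hecke} is therefore annihilated by $\widehat\cD$ in $x$. So is the left hand side, and both have the same initial data at $x=y$.
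\end{proof}

\subsection{The eigenvalues are folded}

\begin{pro}\label{folded}
Let $W$ be any monic complex polynomial. Every eigenvalue $\cD$ on $\cS\otimes F_W$ is folded, with Wronski polynomial $W$. The exponent of any folded operator lies in $\Z^n$.
\end{pro}
\begin{proof}
Fix a Hermitian product on $F_W$ and a unit eigenvector $v$. For $x\in\C$, the element $h_{x,P}=\int_{\bar x}^xL^\infty_P(z)dz$ lies in the real Lie algebra $\fj$. Its exponential is the jet at $\tau=\infty$ of the unitary loop $1-P+\frac{x-\tau}{\bar x-\tau}P$. On $F_W$ we have
\[
W(y)\exp\int_y^xL^{F_W}_P=\bigotimes_a\bigl((y-x_a)+(x-y)P\bigr)=:\Theta_P(x,y),
\]
which is polynomial in $x$ and $y$. Define
\[
\Psi(x)=\frac{(x-\bar x)^{n-1}}{(n-1)!}\int\bigl\langle\bigl(\rho_q(e^{h_{x,P}})\otimes\Theta_P(x,\bar x)\bigr)v,v\bigr\rangle\,dP .
\]
Since $\rho_q$ is unitary and $v$ is smooth, $\Psi$ and all its derivatives have polynomial growth on $\C$.

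The function $\Psi$ is also real analytic. Indeed, for $\phi\in H_q$, consider the $F_W$-valued function $g\mapsto\langle(\rho_q(g)\otimes1)v,\phi\rangle$ on $J$. As $v$ is an eigenvector of $\Delta_{F_W}$, this function solves an elliptic system with analytic coefficients, whose principal part is the Laplacian of $J$. It is therefore analytic.

So $\Psi$ extends to a holomorphic function $\Psi(x,y)$ on a connected neighborhood of $\{y=\bar x\}$. Take a real $x_0$ with $W(x_0)\ne0$. By Proposition \ref{cauchy},
\begin{equation}\label{PsiK}
\Psi(x,y)=W(y)K(x,y)
\end{equation}
near $(x_0,x_0)$. By analytic continuation, $\cD$ annihilates $\Psi$ in $x$ everywhere, and the determinant $\det(\partial_x^i\partial_y^j\Psi)_{0\le i,j<n}$ vanishes on no open set. Near any point of $\C$, the functions $\partial_y^j\Psi(\cdot,y)$ for suitable $y$ are thus $n$ independent holomorphic solutions. Hence all solutions are entire, and \eqref{PsiK} holds along the whole of $\{y=\bar x\}$. Since $-B_1=\sum_iq_i+W'/W$, the Wronski polynomial is $W$.

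Let $\mathbf Y_k$ be the Wronski matrix of $Y_k$. The transport matrix $\mathbf T(x,y)=\mathbf Y_k(x)\mathbf Y_k(y)^{-1}$ is independent of $k$ and satisfies
\[
\mathbf T_{in}=\partial_x^{i-1}K,\qquad \mathbf T_{i,j-1}=-\partial_y\mathbf T_{ij}+B_{n+1-j}(y)\mathbf T_{in}.
\]
So $\mathbf T(x,\bar x)$ has polynomial growth as $x\to\infty$. Write $Y_{-1-k}=Y_kC_k$ with $C_k$ constant. Then
\[
\mathbf T(x,\bar x)=\mathbf Y_k(x)\,C_k\,\mathbf Y_{-1-k}(\bar x)^{-1}.
\]
On the rays $\arg x=\theta_k$ and $\arg x=\theta_{k+1}$, the matrices $\mathbf Y_k(x)e^{-Q(x)}$ and $\mathbf Y_{-1-k}(\bar x)e^{-Q(\bar x)}$ and their inverses have polynomial growth. Therefore so does $e^{Q(x)}C_ke^{-Q(\bar x)}$. As $Q$ is real, its $(i,j)$ entry has modulus
\[
|(C_k)_{ij}|\,e^{{\rm Re}(Q_i-Q_j)(x)}.
\]
For $i\ne j$, the exponential grows faster than any power on one of the two rays. Hence $C_k$ is diagonal.

By definition $S_0C_0=1$, so $S_0=C_0=1$. For $k\ge1$ we have $C_{k-1}=S_kC_kS_{-k}$, where $S_k$ and $S_{-k}$ are unitriangular of the same kind. Comparing diagonals gives $C_k=1$ inductively, and \eqref{fold} follows.

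Finally, for any folded operator,
\[
Y_mS_{m+1}=Y_{m+1}=Y_{-m-1}e^{2\pi\I\mu}=Y_me^{2\pi\I\mu}.
\]
Thus the diagonal matrix $e^{2\pi\I\mu}$ is unipotent, and $\mu\in\Z^n$.
\end{proof}

\section{The manifold of folded operators and multiplicity one}

Let $\mathcal X$ be the manifold of triples $(q,W,b)$, where $q$ is complex and close to $\cQ$, $W$ is monic of degree $M$, and $b$ is the list of coefficients of polynomials $W^kB_k$ satisfying \eqref{type}. We identify a triple with the corresponding operator, and write $\mathcal X_q$ for the part with fixed $q$. By Sibuya's theorem \cite{Sib}, the exponent, the Stokes matrices, and the row $Y_0$ near $z=+\infty$ depend holomorphically on the point of $\mathcal X$. We regard $S=(S_1,\ldots,S_m)$ as a point of $\C^N$, and put $\one=(1,\ldots,1)$ and $|\mu|=\sum_i\mu_i$.

\subsection{Folded operators with many apparent singularities}

The following proof uses the $\bar\partial$ description of Stokes data, as in \cite{Mal}.

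\begin{pro}\label{manifold}
Let $\Omega$ be the product of a small complex ball around a point of $\cQ$ and any ball in $\C^N$, and let $\mu\in\Z^n$. For all large integers $\kappa$ the following holds, with $M=|\mu|+\kappa n+N$. The folded operators with $(q,S)\in\Omega$ and exponent $\mu+\kappa\one$ have Wronski polynomial of degree $M$, and form a complex submanifold $Z\subset\mathcal X$. The projection of $Z$ to $q$ is a submersion, whose fibers $Z_q$ are connected of dimension $M$.
\end{pro}
\begin{proof}
Take $|\arg z|\le\pi$. Choose smooth functions $\varphi_k$ on $\C$ which for $|z|\ge1$ depend only on $|\arg z|$, vanish for $|\arg z|\le\theta_k-\delta$, and equal one for $|\arg z|\ge\theta_k+\delta$. Set
\[
C=\bigl(1+\varphi_1(S_1-1)\bigr)\cdots\bigl(1+\varphi_m(S_m-1)\bigr),\qquad
\alpha=e^QC^{-1}(\bar\partial C)e^{-Q}.
\]
For $|z|\ge1$, the form $\alpha$ is supported near the rays $\arg z=\pm\theta_k$. There $C^{-1}\bar\partial C$ is strictly triangular of the same kind as $S_k$, so $\alpha$ and its derivatives decay exponentially.

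Consider the smooth bundle on $\mathbb P^1$ whose sections are the rows $g$ with $gz^{-\mu}$ smooth at infinity. The operator $g\mapsto\bar\partial g-g\alpha$ makes it a holomorphic bundle $\mathcal V_\mu$ of degree $|\mu|$, depending holomorphically on $(q,S)$. A section $g$ is holomorphic exactly when $f=ge^QC^{-1}$ is entire.

We claim that the folded operators with data $(q,S,\mu)$ correspond bijectively, by $f=Y_0$, to the holomorphic sections with $gz^{-\mu}\to\one$ at infinity. A folded operator gives such a section by \eqref{can} and \eqref{fold}.

Conversely, take such a section. Since $\bar\partial(gz^{-\mu})$ is flat at infinity, $gz^{-\mu}$ has an asymptotic power series in $z^{-1}$. So for $0\le k\le m$, the row $fS_1\cdots S_k$ satisfies \eqref{can} both in the $k$-th sector and in its mirror image. These sectors cover a neighborhood of infinity. By Liouville's theorem, each maximal minor of $(f_i^{(j)})_{0\le j\le n}$ is a polynomial times $e^{\sum Q_i}$, and for the Wronskian this polynomial has degree $|\mu|+N$. The monic operator annihilating $f$ therefore has rational coefficients. The asymptotics show that it has type $q$, and that it is folded with Stokes matrices $S$. This proves the claim.

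Now $\mathcal V_{\mu+\kappa\one}=\mathcal V_\mu\otimes\mathcal O(\kappa)$. At each $(q,S)$ we have $H^1(\mathcal V_\mu\otimes\mathcal O(\kappa-1))=0$ for large $\kappa$. This condition is open in $(q,S)$ and persists as $\kappa$ increases, so it holds on the compact set $\overline\Omega$ for all large $\kappa$. The spaces $H^0(\mathcal V_{\mu+\kappa\one})$ then form a holomorphic vector bundle over $\Omega$ of rank $|\mu|+\kappa n+n$, and evaluation at infinity is surjective. So the normalized sections form an affine bundle $\mathcal A\to\Omega$ of rank $M-N$.

The map $\mathcal A\to\mathcal X$ is holomorphic, with image $Z$. Locally over $\Omega$, finitely many derivatives of $f$ at a large positive point give affine coordinates on the fibers of $\mathcal A$. These coordinates and $(q,S)$ extend holomorphically to $\mathcal X$. So the map has holomorphic local left inverses, and it is an embedding.
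\end{proof}

Since $S$ is continuous and the exponent is integral, any point of $\mathcal X$ near $Z$ which is folded with Wronski polynomial $W$ belongs to $Z$.

\subsection{Multiplicities along the Wronski map}

Fix a real $q$, and let $\pi:Z_q\to\C^M$ be the map $(W,b)\mapsto W$. For $x=(W,b)\in\mathcal X_q$, write $G(x)$ for the generalized eigenspace of $x$ in $\cS\otimes F_W$. Put $\Sigma=\{x:G(x)\ne0\}$. For $x\in Z_q$, let $\mathsf A_x$ be the local algebra at $x$ of the fiber of $\pi$.

\begin{pro}\label{free}
Suppose that $Z_q$ meets $\Sigma$. Then $Z_q\subset\Sigma$. Moreover, there is an integer $r\ge1$ such that
\[
G(x)\cong\mathsf A_x^{\oplus r}
\]
as modules over the Hamiltonians, for every $x\in Z_q$ whose Wronski polynomial has only real zeros.
\end{pro}
\begin{proof}
Let $x_0=(W_0,b_0)\in\mathcal X_q$. By Lemma \ref{pert} and finite dimensional perturbation theory, there is a holomorphic vector bundle $\cE$ near $W_0$ with fiber $\cE_{W_0}=G(x_0)$, on which the coefficients $\hat b(W)$ of the $W^k\widehat B_k$ act as commuting holomorphic endomorphisms. For $(W,b)$ near $x_0$, the space $G(W,b)$ is the generalized $b$-eigenspace in $\cE_W$. Hence $\Sigma$ is closed and analytic.

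Let $x_0\in\Sigma\cap Z_q$. Near $x_0$, the set $\Sigma$ is finite over a neighborhood of $W_0$ and maps onto it, so it has dimension $M$. By Proposition \ref{folded}, it is contained near $x_0$ in the $M$-dimensional manifold $Z_q$. So the two sets agree near $x_0$. Thus $\Sigma\cap Z_q$ is open and closed in $Z_q$. It follows that $Z_q\subset\Sigma$ and that $\pi$ is locally finite.

The locus where $d\pi$ is invertible is the complement of a proper analytic subset of $Z_q$, and is therefore connected. At a point of this locus, $\hat b(W)$ has a single eigenvalue on each nearby $\cE_W$. So $\dim G(x)$ is constant on the locus. Call this constant $r$.

Suppose now that $x_0\in Z_q$ and that $W_0$ has only real zeros. Substituting $(W,\hat b(W))$ in convergent power series makes the stalk $\mathcal M$ of $\cE$ at $W_0$ a module over $\mathcal O_{\mathcal X_q,x_0}$. Let $h$ be a germ vanishing on $Z_q$. If $W$ is near $W_0$ and has distinct real zeros, then $F_W$ is unitary. So $\hat b(W)$ is diagonalizable, with eigenvalues in $Z_q$, and $h(W,\hat b(W))=0$. Such $W$ form an open subset of $\R^M$ accumulating at $W_0$. Hence $h$ acts by zero on $\mathcal M$.

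So $\mathcal M$ is a finite module over the regular local ring $\mathcal O_{Z_q,x_0}$ of dimension $M$. The $M$ coordinates of $W-W_0$ form a regular sequence on $\mathcal M$. By the Auslander--Buchsbaum formula, $\mathcal M$ is free, of some rank $r'$. Therefore $G(x_0)\cong\mathsf A_{x_0}^{\oplus r'}$. A generic nearby fiber of $\pi$ has $\dim\mathsf A_{x_0}$ points near $x_0$, each contributing $r$ to the rank of $\cE$. So $r'=r$.
\end{proof}

\subsection{Simple eigenvalues with prescribed exponent}

Call $q\in\cQ$ \emph{good} if the Hamiltonians on $H_q$, with $l=0$, have a simple eigenvalue. By Lemma \ref{cont}, good types exist.

\begin{lem}\label{add}
Suppose that $H_q$ carries a simple eigenvalue with exponent $\mu^0$. For every $\nu\in\Z_{\ge0}^n$ there are distinct real points $x_a$ such that $H_q\otimes\bigotimes_a\C^n(x_a)$ carries a simple eigenvalue with exponent $\mu^0+\nu$.
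\end{lem}
\begin{proof}
We add the points one at a time. Let $v$ span a simple eigenspace with exponent $\mu$. Choose finitely many real $z$ such that $\Delta_F$ and the $\widehat B_k(z)$ distinguish $v$ from all other eigenvectors.

Add a factor $\C^n$ at the point $1/\sigma$. This adds $-\sigma E_{ij}/(1-\sigma z)$ to $L_{ij}(z)$, which is holomorphic at $\sigma=0$ and vanishes there. By Lemma \ref{formal}, the new operators $\hat\mu_j$ do not depend on $\sigma$. At $\sigma=0$, the vector $v\otimes e_i$ spans a one dimensional joint eigenspace of the chosen operators and the $\hat\mu_j$, with exponent $\mu+e_i$. By Lemma \ref{pert}, this eigenline persists for small real $\sigma\ne0$. It is preserved by all the Hamiltonians, so it gives a simple eigenvalue. Its exponent is integral by Proposition \ref{folded}, and hence equals $\mu+e_i$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

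The eigenbasis was constructed after Lemma \ref{pert}. By Lemma \ref{weyl}(a) and Proposition \ref{folded}, all eigenvalues lie in $\Op(q,\mathbf z,\boldsymbol\lambda)$. It remains to prove that $\dim G(V,\cD)=1$ for every $\cD$ in this set.

\paragraph{Stabilization.} Let $p$ be a monic polynomial with $\kappa$ distinct real zeros, different from the $z_a$. Tensoring $V$ with the one dimensional module $V_{(1^n)}$ at each zero of $p$ adds the scalar $p'/p$ to $L$. It therefore replaces $\widehat\cD$ by $p\widehat\cD p^{-1}$ and does not change multiplicities. Likewise, $\cD\mapsto p\cD p^{-1}$ preserves the class of folded operators and their Stokes matrices. It replaces $(\mu,W)$ by $(\mu+\kappa\one,p^nW)$.

\paragraph{The theorem for good $q$.} Let $\cD\in\Op(q,\mathbf z,\boldsymbol\lambda)$ have exponent $\mu$. After a stabilization, we may assume that $\mu-\mu^0\in\Z_{\ge0}^n$. Lemma \ref{add} gives a simple eigenvalue $\cD'$ with the same exponent $\mu$, whose Wronski polynomial has distinct real zeros. Choose $\Omega$ containing the Stokes data of both $\cD$ and $\cD'$. Choose $\kappa$ as in Proposition \ref{manifold}, and $p$ whose zeros avoid the singular points of both operators. Then $x=p\cD p^{-1}$ and $x'=p\cD'p^{-1}$ lie in the same connected manifold $Z_q$.

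By Lemma \ref{weyl}, $G(x')$ is a line. So Proposition \ref{free} applies with $r=1$, and $G(x)\cong\mathsf A_x$ is a nonzero cyclic module over the Hamiltonians. By Lemma \ref{weyl}(b) and stabilization, $G(V,\cD)$ is a nonzero quotient of it. The Hamiltonians act on $G(V,\cD)$ by scalars, so it is a line.

\paragraph{Every $q$ is good.} Let $q_0\in\cQ$, and let $\cD_0$ be an eigenvalue on $H_{q_0}$ of multiplicity $d$. We show that for real $q$ near $q_0$ there is an eigenvalue on $H_q$ of the same multiplicity.

Stabilize so that $x_0=p\cD_0p^{-1}$ lies on a manifold $Z$ as in Proposition \ref{manifold}. By Lemma \ref{weyl}(b), the Hamiltonians act on $G(x_0)$ by scalars. But $G(x_0)\cong\mathsf A_{x_0}^{\oplus r}$, and they generate $\mathsf A_{x_0}$. Hence $\mathsf A_{x_0}=\C$, that is, $d\pi$ is invertible at $x_0$. So $(q,W)$ are local coordinates on $Z$ at $x_0$. Taking $W=p^n$, we see that for each $q$ near $q_0$ there is at most one folded operator of type $q$ near $\cD_0$ with Wronski polynomial $1$.

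On the other hand, by Lemma \ref{cont} the eigenvalues on $H_q$ near $\cD_0$ have total multiplicity $d$. They are folded with Wronski polynomial $1$, so there is only one of them, and it has multiplicity $d$.

Taking $d=1$ shows that the good types form an open set. If $q_0$ is not good, then $d>1$. The nearby types then have a multiple eigenvalue, and are not good by the previous paragraph of the proof. So the good types form a nonempty open and closed subset of the convex set $\cQ$. This completes the proof. \qed

\subsection{Proof of Theorem \ref{thm2}}

Let the diagonal torus act on the Fock space so that the vacuum is fixed and $L^\infty_{ij}$ has the weight of $E_{ij}$. The Hamiltonians preserve the weight spaces of $H_q\otimes V_\lambda$, which are finite dimensional and independent of $t$. We work in one of them. By Theorem \ref{thm1}, the spectrum is simple for every real $t$, so the eigenlines form continuous families.

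With $\zeta=tz$ we have
\[
t^{-n}\widehat\cD=\cdet\bigl(\partial_\zeta-D-E/\zeta+O(t^{-1})\bigr).
\]
Hence the operators $t^{-k}\widehat B_k(\zeta/t)$ converge to the Hamiltonians of the second order pole on $V_\lambda$.

Next fix $i<j$. Let $z_{ij}=-t(d_i-d_j)/(u_i-u_j)$ and $y=q_i(z_{ij})=q_j(z_{ij})$. With $\widehat B_0=1$,
\[
\sum_{k=0}^n\widehat B_k(z_{ij})y^{n-k}=\bigl(\cdet(y+\partial_z-L(z))\cdot1\bigr)\big|_{z=z_{ij}} .
\]
For $k\ne i,j$ we have $y-L_{kk}(z_{ij})=c_kt+O(t^{-1})$, where $c_k\ne0$ because the slopes are distinct. The entries $y-L_{ii}(z_{ij})$ and $y-L_{jj}(z_{ij})$ are $O(t^{-1})$. All other entries, and all derivatives of entries, are $O(1)$. A term of order $t^{n-2}$ must therefore contain the $n-2$ large entries undifferentiated, and its other two factors come from the block with indices $i,j$. Thus
\[
t^{2-n}\sum_{k=0}^n\widehat B_k(z_{ij})y^{n-k}\longrightarrow
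-\Bigl(\prod_{k\ne i,j}c_k\Bigr)\bigl(u_j+(u_j-u_i)a_{ij}^*a_{ij}\bigr).
\]

The two kinds of limits have simple joint spectrum, with eigenvectors $|\nu\rangle\otimes v_b$. Some real linear combination of the above self-adjoint operators therefore converges to a matrix with distinct eigenvalues. For large $t$ its eigenlines are the joint eigenlines of the Hamiltonians, and they converge to the lines $\C\,|\nu\rangle\otimes v_b$. \qed

\begin{thebibliography}{99}
\bibitem{ALTZ} A. Alexandrov, S. Leurent, Z. Tsuboi and A. Zabrodin, \emph{The master T-operator for the Gaudin model and the KP hierarchy}, Nuclear Phys. B 883 (2014).
\bibitem{BJL} W. Balser, W. Jurkat and D. Lutz, \emph{Birkhoff invariants and Stokes' multipliers for meromorphic linear differential equations}, J. Math. Anal. Appl. 71 (1979).
\bibitem{BG} V. Buslaev and V. Grecchi, \emph{Equivalence of unstable anharmonic oscillators and double wells}, J. Phys. A 26 (1993).
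\bibitem{CG} L. Corwin and F. Greenleaf, \emph{Representations of nilpotent Lie groups and their applications, Part I}, Cambridge University Press, 1990.
\bibitem{EFK} P. Etingof, E. Frenkel and D. Kazhdan, \emph{A general framework for the analytic Langlands correspondence}, arXiv:2311.03743.
\bibitem{FFR} B. Feigin, E. Frenkel and L. Rybnikov, \emph{Opers with irregular singularity and spectra of the shift of argument subalgebra}, Duke Math. J. 155 (2010).
\bibitem{FFTL} B. Feigin, E. Frenkel and V. Toledano Laredo, \emph{Gaudin models with irregular singularities}, Adv. Math. 223 (2010).
\bibitem{FR} G. Felder and G. Rembado, \emph{Singular modules for affine Lie algebras, and applications to irregular WZNW conformal blocks}, Selecta Math. 29 (2023).
\bibitem{GW} D. Gaiotto and E. Witten, \emph{Gauge theory and the analytic form of the geometric Langlands program}, arXiv:2107.01732.
\bibitem{GLZ} S. Garoufalidis, T. L\^e and D. Zeilberger, \emph{The quantum MacMahon master theorem}, Proc. Natl. Acad. Sci. USA 103 (2006).
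\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, second edition, Springer, 1976.
\bibitem{KW} D. Klyuev and A. Wang, \emph{On the analytic Langlands correspondence for ${\rm PGL}_2$ in genus 0 with wild ramification}, arXiv:2312.01030.
\bibitem{Mal} B. Malgrange, \emph{La classification des connexions irr\'eguli\`eres \`a une variable}, Progr. Math. 37, Birkh\"auser, 1983.
\bibitem{Mol} A. Molev, \emph{Sugawara operators for classical Lie algebras}, American Mathematical Society, 2018.
\bibitem{MTV1} E. Mukhin, V. Tarasov and A. Varchenko, \emph{Bethe eigenvectors of higher transfer matrices}, J. Stat. Mech. (2006), P08002.
\bibitem{MTV2} E. Mukhin, V. Tarasov and A. Varchenko, \emph{The B. and M. Shapiro conjecture in real algebraic geometry and the Bethe ansatz}, Ann. of Math. 170 (2009).
\bibitem{MTV3} E. Mukhin, V. Tarasov and A. Varchenko, \emph{Schubert calculus and representations of the general linear group}, J. Amer. Math. Soc. 22 (2009).
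\bibitem{MTV4} E. Mukhin, V. Tarasov and A. Varchenko, \emph{Spaces of quasi-exponentials and representations of $\gl_N$}, J. Phys. A 41 (2008).
\bibitem{Nel} E. Nelson, \emph{Analytic vectors}, Ann. of Math. 70 (1959).
\bibitem{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics I}, Academic Press, 1980.
\bibitem{Ryb} L. Rybnikov, \emph{The argument shift method and the Gaudin model}, Funct. Anal. Appl. 40 (2006).
\bibitem{Sib} Y. Sibuya, \emph{Perturbation of linear ordinary differential equations at irregular singular points}, Funkcial. Ekvac. 11 (1968).
\bibitem{Tal} D. Talalaev, \emph{The quantum Gaudin system}, Funct. Anal. Appl. 40 (2006).
\bibitem{Xu} X. Xu, \emph{On a factorization of Stokes matrices at a third order pole via isomonodromy deformation}, arXiv:2611.41194.
\bibitem{Xu2} X. Xu, \emph{Quantum Stokes matrices and quantum Riemann-Hilbert-Birkhoff maps}, arXiv:2606.31809.
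\end{thebibliography}
\end{document}
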